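\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Sp}{\mathbb S}
\newcommand{\PP}{\mathbb P}
\newcommand{\RP}{\mathbb{R}P^\infty}
\newcommand{\K}{\mathcal K}
\newcommand{\G}{\Gamma}
\newcommand{\s}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}

\begin{document}

\title[Sharp homology stability for $\Out(F_n)$]{Sharp homology stability for outer automorphism groups of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The groups $\Aut(F_n)$ and $\Out(F_n)$ are shown to have the same $i$th integral homology, via the quotient map, whenever $n>3i/2$. For every $i\equiv3$ mod $4$ this is the exact threshold. We also give a range for surjectivity, and show that $H_i(\Out(F_n))$ has its stable value for $n\ge 3i/2+2$. These bounds too are exact for infinitely many $i$. The unstable classes are detected by sending a graph to its set of double covers and applying topological $K$--theory.
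\end{abstract}

\maketitle

\section{Introduction}

The main result of this paper is that the quotient map $\gamma\colon\Aut(F_n)\to\Out(F_n)$ is an isomorphism on the integral homology group $H_i$ for
$$n>3i/2,$$
and that for every $i\equiv 3$ mod $4$ it fails to be injective at the next lower value, $n=(3i-1)/2$. We also show that $\gamma_*$ is surjective for $n\ge 3i/2-1$, except at the pairs $(n,i)=(12k+5,8k+4)$, where its cokernel is $\Z/2$. Finally, $H_i(\Out(F_n))$ has its stable value for $n\ge 3i/2+2$, but not for $(n,i)=(12k+6,8k+3)$. Thus each of the three thresholds is determined exactly for infinitely many $i$. We do not determine them for every $i$. In particular we leave open whether $\gamma_*$ is always injective when $n=3i/2$.

Hatcher and Vogtmann \cite{HV}, correcting and improving \cite{H}, obtained the range $n\ge 2i+4$ for $\gamma_*$ to be an isomorphism; see also the erratum \cite{HVW}. We know of no later improvement for this map in integral homology. The stable groups are those of the symmetric groups, by a theorem of Galatius \cite{Gal}. The relative group $H_i(\Out(F_n),\Aut(F_n))$ is $H_{i-2}(\Out(F_n);\Z^n)$, and for $i=3$ it was computed by Satoh \cite{Sat}: it is $\Z/2$ for $n=2,3$ and zero for $n\ge4$. This agrees with our results.

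More is known about the inclusions $\alpha\colon\Aut(F_{n-1})\to\Aut(F_n)$. Using the theory of Randal-Williams \cite{RW}, Wang \cite{Wang} proved that their relative mod $2$ homology vanishes in degrees below $\frac23(n-1)$, and that the slope $\frac23$ is optimal. We reprove her vanishing line integrally along the way. Her periodic classes are detected in $GL_n(\F_2)$, which is a quotient of $\Out(F_n)$, so they do not show that $\gamma_*$ ever fails to be an isomorphism. Indeed the range for $\gamma$ turns out to be slightly larger than the range for $\alpha$.

Our geometric input is the Degree Theorem of \cite{Cerf,HV}. The algebraic framework is that of Galatius, Kupers and Randal-Williams \cite{GKRW1}. The use of a Dyer--Lashof operation to pass from slope $\frac12$ to slope $\frac23$ comes from their work on $GL_n(\F_2)$ \cite{GKRW2}, and was adapted to $GL_n(\Z)$ in \cite{KMP}. The detection of periodic families by $K$--theory follows Adams \cite{Adams}. Maps from graphs to classifying spaces were used earlier by Lahtinen \cite{Lah} to detect unstable mod $2$ classes of $F_n\rtimes\Aut(F_n)$.

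\section{Tools and plan of the proof}\label{tools}

As in \cite{HV}, let $\G_{n,q+1}=F_n^q\rtimes\Aut(F_n)$ be the group of homotopy classes of self-equivalences of a graph of rank $n$ relative to distinguished points $v_0,\dots,v_q$. We treat all ranks at once by using graded spectra.

A \emph{graded spectrum} $X$ is a sequence of connective spectra $X(n)$, indexed by the \emph{rank} $n\ge0$. Ranks add under smash product. We write $\pi_{n,d}X=\pi_dX(n)$, and similarly for homology. The sphere $S^d$ placed in rank $n$ is $S^{n,d}$, and $\Sigma^{n,d}X=S^{n,d}\wedge X$. We call $X$ \emph{$k$--connective} if $\pi_{n,d}X=0$ for $d<k$. The \emph{height} of the bidegree $(n,d)$ is
$$3d-2n,$$
and $X\ge c$ means that $\pi_{n,d}X=0$ in heights less than $c$. By the Hurewicz theorem this can be tested in homology. If $X\ge c$, then in heights at most $c+2$ we have $\pi_{n,d}X=H_{n,d}X$ and $H_{n,d}(X;\F_2)=\pi_{n,d}X\otimes\F_2$. The graded spectra below have finitely generated homology in each bidegree.

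Put $P_q(n)=\Sigma^\infty_+B\G_{n,q+1}$ and $R=P_0$. Wedge sum at $v_0$ makes $R$ a graded $E_\infty$ ring and $P_q$ an $R$--module. Let $\s\in\pi_{1,0}R$ be the class of a point, so that multiplication by $\s$ is $\alpha$. An element of a group gives a class in $\pi_1$ of the suspension spectrum of its classifying space. In this way inversion in $F_1$ gives $\ep\in\pi_{1,1}R$, and the exchange of the generators of $F_2$ gives $\tau\in\pi_{2,1}R$. Set
$$\la=\tau+\s\ep .$$
Then $2\la=0$ in $R$. The heights of $\s,\la,\ep$ are $-2,-1,1$. For a module $X$, the cofibers of multiplication by $\s$ and $\la$ are $X/\s$ and $X/\la$, and the iterated cofiber is $X/(\s,\la)$. The connecting map $X/\s\to\Sigma^{1,1}X$ is called $\delta$.

Let $A$ be a graded $E_\infty$ ring with $A(0)=\Sp$, and let $\mathcal S$ be a set of bidegrees closed under increasing $d$. An $A$--module $X$ \emph{has its cells in} $\mathcal S$ if $\pi_{n,d}(\Sp\wedge_AX)=0$ for $(n,d)\notin\mathcal S$. In that case $X$ can be built from the free modules $\Sigma^{n,d}A$ with $(n,d)\in\mathcal S$. Indeed, induction on rank gives a filtration of $X$ whose quotients are the free modules on the spectra $(\Sp\wedge_AX)(n)$. For example, if $A/\s\ge c$ and $X$ has its cells in heights at least $c'$, then $X/\s\ge c+c'$.

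We write $\PP(X)=\bigvee_j(X^{\wedge j})_{hS_j}$ for the free $E_\infty$ ring on $X$. By \cite{CLM}, its mod $2$ homology is polynomial on the classes $Q_{j_1}\cdots Q_{j_r}u$ with $r\ge 0$ and $1\le j_1\le\dots\le j_r$, where $u$ runs through a basis of $H_*(X;\F_2)$. The operation $Q_j$ sends bidegree $(n,d)$ to $(2n,2d+j)$, hence height $h$ to $2h+3j$. It is additive, $Q_0u=u^2$, and $Q_j(uv)=\sum_{a+b=j}Q_au\,Q_bv$. For odd $p$ the same source gives $H_d(S_n,S_{n-1};\F_p)=0$ for $d<n$.

The proof goes as follows. The Degree Theorem shows that in low heights $R$ is approximated by a ring with three $E_\infty$ cells, which we analyze with the help of $K$--theory (Sections~\ref{graphs}--\ref{covers}). This gives the range for $\alpha$ (Section~\ref{first}). In low heights the relative homology of $\gamma$ is, up to a shift in degree, a quotient of that of $\G_{n,1}\to\G_{n,2}$. We find the lowest nonzero groups of the latter in Section~\ref{second}, and show in Section~\ref{conj} that they contribute nothing to the kernel of $\gamma_*$. The main results are deduced in Section~\ref{quot}.

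\section{Graphs and their lobes}\label{graphs}

Let $\K_q$ be the following category. An object is a finite connected graph without separating edges, with distinguished vertices $v_0,\dots,v_q$ which may coincide, and with all other vertices of valence at least three. A morphism is a forest collapse followed by an isomorphism. The rank $n$ part of $|\K_q|$ is the homotopy quotient by $\G_{n,q+1}$ of the spine of the space of marked graphs of this kind. This spine is contractible \cite[Section 3]{HV}, since separating edges can be shrunk uniformly to points. Thus $P_q=\Sigma_+^\infty|\K_q|$, compatibly with wedge sum.

We form classifying spaces from the groupoids of chains $G_0\to\dots\to G_p$. If $\K'\subset\K''$ are full subcategories closed under collapses, then $|\K''|/|\K'|$ is assembled from the chains with $G_0$ in $\K''$ but not in $\K'$.

Let $|v_0|$ be the valence of $v_0$ plus the number of $j\ge1$ with $v_j=v_0$. The \emph{degree} of a graph of rank $n$ is $2n+q-|v_0|$. It is additive under wedge sum and does not increase under collapses. By the Degree Theorem \cite[Theorem 1]{HV}, the graphs of degree at most $k$ span a $(k-1)$--connected subcomplex of the spine. For any of the subquotients $X$ of $P_q$ considered below, let $X^{[k]}$ be the $k$th quotient of the filtration by degree. Passing to homotopy orbits, we conclude that
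\begin{equation}\label{degree}
P_q^{[k]}\ \text{is $k$--connective.}
\end{equation}

A \emph{lobe} of $G$ is the closure of a component of $G-v_0$. It is \emph{labeled} if this component contains some $v_j$. A lobe of rank $m$ has at most $m+1$ half-edges at $v_0$. It therefore contributes at least $m-1$ to the degree, and at least $m$ if it is labeled. A collapse takes each lobe to a wedge of one or more lobes.

\begin{proposition}\label{Pcells}
The $R$--module $P_q$ has its cells in the region $d\ge n$.
\end{proposition}

\begin{proof}
The graphs whose labeled lobes have total rank at most $m$ are closed under collapses, and define a submodule $U_m$ of $P_q$. Let $V_m$ be the rank $m$ part of $U_m/U_{m-1}$, that is, the cofiber of $U_{m-1}(m)\to P_q(m)$. Separating the unlabeled lobes of $G_0$ from the rest splits a chain canonically as a wedge of two chains. Hence $U_m/U_{m-1}\simeq R\wedge V_m$, compatibly with degree, and it suffices to show that $V_m$ is $m$--connective.

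Assume inductively that $V_l^{[k]}$ is $k$--connective for all $k$ and all $l<m$. By \eqref{degree} so is $(R\wedge V_l)^{[k]}=\bigvee_{a+b=k}R^{[a]}\wedge V_l^{[b]}$, and hence so is $U_{m-1}^{[k]}$. By \eqref{degree} again, the cofiber $V_m^{[k]}$ is $k$--connective. Since $V_m^{[k]}=0$ for $k<m$, the result follows.
\end{proof}

Now let $R^j\subset R$ be given by the graphs with at least $j$ lobes, and put $L=R^1/R^2$. This filtration is finite in each rank and makes $R$ a filtered $E_\infty$ ring. Splitting a chain according to the lobes of $G_0$ identifies the associated graded ring with $\PP(L)$. Note that $L(1)=\Sigma^\infty_+BC_2$. The first assertion below is a form of the connectivity theorem for free factorizations in \cite{Cerf}; see also \cite{Hep}.

\begin{proposition}\label{Lconn}
The spectrum $L(n)$ is $(n-1)$--connective, and $\pi_1L(2)=0$. The group $\pi_2L(3)$ is generated by a class $\rho$ whose boundary in $\pi_1R^2(3)$ is $\s\la$.
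\end{proposition}

\begin{proof}
The spectrum $R^2(n)$ is built from extended powers of the $L(m)$ with $m<n$. So the induction just used shows that $L^{[k]}$ is $k$--connective. As $L^{[k]}(n)=0$ for $k<n-1$, it follows that $L(n)$ is $(n-1)$--connective and that $\pi_{n-1}L(n)$ is a quotient of $H_{n-1}L^{[n-1]}(n)$.

Let $\Theta_r$ be the graph with two vertices joined by edges $1,\dots,r$. The only one-lobed graph of rank $2$ and degree $1$ is $\Theta_3$. Its automorphism group $S_3$ permutes its three collapses, so $H_1L^{[1]}(2)=H_1(S_3,S_2)=0$.

The one-lobed graphs of rank $3$ and degree $2$ are $\Theta_4$ and the three graphs $\Theta_{ij|kl}$ obtained by blowing up its second vertex into an edge $e$. For each of these three take the poset of its forest collapses, and identify the three copies of $\Theta_4$ and of its collapses. The result $X$ is a union of three cones along a common cone, so it is contractible, and $S_4$ acts on it. If $X'\subset X$ consists of the graphs with more than one lobe, then $L^{[2]}(3)=\Sigma^\infty(X/X')_{hS_4}$.

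The complex $X'$ is a graph. It has three orbits of vertices, represented by
$$\Theta_4/\{1\},\qquad \Theta_{12|34}/\{1\},\qquad \Theta_{12|34}/\{1,3\},$$
with stabilizers $S_3$, $\langle(34)\rangle$ and $\langle t\rangle$, where $t=(13)(24)$. There are two orbits of edges. They join the middle vertex to the other two, and have stabilizers $\langle(34)\rangle$ and $1$. Hence $X'_{hS_4}=B(S_3*\langle t\rangle)$, and we must compute $H_2(S_4,S_3*\langle t\rangle)$.

The map $H_1(S_3*\langle t\rangle)\to H_1(S_4)$ is onto, with kernel $\Z/2$ generated by $t$, both integrally and mod $2$. On $H_2(-;\F_2)$ the map is onto as well. Indeed, the Stiefel--Whitney classes $w_1^2,w_2$ of the permutation representation form a basis of $H^2(S_4;\F_2)$; only the first is nonzero on $\langle(34)\rangle$, and only the second on $\langle t\rangle$. So the relative $H_2$ is one-dimensional mod $2$. Since $H_2(S_4)=\Z/2$, the integral relative group is a cyclic $2$--group, generated by any class with boundary $t$. Finally, $t$ acts on the rose $\Theta_{12|34}/\{1,3\}$ by exchanging the petals $2,4$ and inverting $e$. Its class is therefore $\s\tau+\s^2\ep=\s\la$.
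\end{proof}

\section{A ring with three cells}\label{model}

The classes $\tau$ and $\la$ are already defined in the free ring $A_0=\PP(S^{1,0}\vee S^{1,1})$ on $\s$ and $\ep$, and $\tau=Q_1\s$ in mod $2$ homology. Let
$$A=A_0\wedge_{\PP(S^{3,1})}\Sp$$
be obtained by attaching an $E_\infty$ cell along $\s\la$. The nullhomotopy $\rho$ gives a ring map $A\to R$. If the three cells are placed in filtration one, this is a filtered map. On associated graded rings it is obtained by applying $\PP$ to
$$(\s,\ep,\rho)\colon S^{1,0}\vee S^{1,1}\vee S^{3,2}\to L.$$

\begin{proposition}\label{Acalc}\leavevmode
\begin{enumerate}
\item[(a)] $A/(\s,\la)\ge0$, and $\pi_{3,2}(A/(\s,\la))$ is cyclic after localization at $2$.
\item[(b)] $A/\s\ge-2$. In height $-2$ the group $\pi_{n,d}(A/\s)$ is a cyclic $2$--group, and it vanishes unless $n\equiv4,7$ mod $12$. In height $-1$ it vanishes for $n\equiv11$ mod $12$.
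\item[(c)] $R/(\s,\la)\ge0$ and $R/\s\ge-2$. The maps to these from $A/(\s,\la)$ and $A/\s$ are onto in heights $0$ and $-2$ respectively.
\end{enumerate}
\end{proposition}

\begin{proof}
At an odd prime $\PP(S^{1,0})/\s\ge0$, and $\PP(S^{1,1}\vee S^{3,2})\ge0$ at every prime. So the filtration gives $A/\s\ge0$, and hence $A/(\s,\la)\ge0$, at odd primes. For (a) and (b) we may therefore work in mod $2$ homology.

The polynomial generators of height at most $1$ in the homology of the associated graded ring of $A$ are
$$\s,\quad\tau,\quad\rho,\quad\ep,\quad\theta=Q_1\tau,\qquad\text{of heights }-2,\,-1,\,0,\,1,\,1.$$
The sequence $\s,\la$ is regular and generates the ideal $(\s,\tau)$. This proves (a).

For (b), put $z=\s\la$, which has height $-3$. The K\"unneth spectral sequence \cite[IV.4.1]{EKMM} for $A/\s=(A_0/\s)\wedge_{\PP(S^{3,1})}\Sp$ starts from the homology of the Koszul complex
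$$H_*(A_0;\F_2)/(\s)\otimes\Lambda\bigl([Q_Iz]\bigr),\qquad \partial[Q_Iz]=Q_Iz ,$$
with one exterior generator for each polynomial generator of $H_*(\PP(S^{3,1});\F_2)$. The generator $e_j=[Q_1^jz]$, $j\ge0$, has rank $3\cdot2^j$ and height $0$. All other exterior generators have height at least $3$. The Cartan formula gives
\begin{equation}\label{cartan}
Q_1z=\tau\la^2+\s^2Q_1\la,\qquad Q_2z\equiv\tau\theta \mod(\s,\tau^2).
\end{equation}
Thus $\partial e_1=\tau^3$, which is not a zero divisor. So we may discard $e_1$ and set $\tau^3=0$ without changing the homology.

The resulting complex lies in heights at least $-2$. Its monomials of negative height are
$$\tau^2\omega\ \text{ in height }-2,\qquad \tau\omega,\ \ \tau^2\ep\,\omega,\ \ \tau^2\theta\,\omega\ \text{ in height }-1,$$
where $\omega$ is a product of distinct $e_j$ with $j\ne1$. There is exactly one $\omega$ in each rank congruent to $0$ or $3$ mod $12$. Each $\partial\omega$ has height $-3$ and so vanishes. Hence $\tau^2\theta\omega=\partial(\tau[Q_2z]\omega)$ is a boundary. The remaining monomials have rank $4$ or $7$ mod $12$ in height $-2$, and rank $2$, $5$ or $8$ mod $12$ in height $-1$. This proves (b).

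For (c), let $L'$ be the cofiber of $(\s,\ep,\rho)$. By Proposition~\ref{Lconn}, $L'(1)$ and $L'(2)$ are $2$--connective, $L'(3)$ is $3$--connective, and $L'(n)$ is $(n-1)$--connective. So $L'\ge1$. The associated graded ring of $\Sp\wedge_AR$ is $\PP(L')$. Hence the cofiber of $A\to R$ is an $A$--module with its cells in heights at least $1$, and (c) follows from (a) and (b).
\end{proof}

Since $z$ vanishes in $A$, equation \eqref{cartan} also shows that
\begin{equation}\label{cube}
\la^3=\s^2Q_1\la\quad\text{in }H_*(A;\F_2).
\end{equation}

\section{Double covers and $K$--theory}\label{covers}

For $G$ in $\K_q$, let $E_q(G)$ be the set of isomorphism classes of double covers of $G$, connected or not, with a chosen point over each of $v_0,\dots,v_q$. The group $C_2^q$ acts freely on $E_q(G)$ by changing the choices over $v_1,\dots,v_q$. Collapses induce bijections, and there are natural identifications
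$$E_q(G'\vee G)=E_0(G')\times E_q(G).$$
By the Barratt--Priddy--Quillen theorem, the spectrum associated to the category of finite free $C_2^q$--sets is $\Sigma^\infty_+BC_2^q$. This construction respects products \cite{GGN}. After summing over all ranks we therefore obtain an $E_\infty$ ring map, and module maps over it,
$$\phi\colon R\to\Sp,\qquad \psi_q\colon P_q\to\Sigma^\infty_+BC_2^q .$$
Here $\phi(\s)=2$. The automorphism $\ep$ acts trivially on $E_0$, while $\tau$ acts by a transposition. So $\phi(\la)$ is the Hopf map $\eta$.

We regard $KO$ as an $R$--algebra through $\phi$. By Wood's theorem $KO/\eta\simeq KU$, so $\phi$ induces maps
$$R/\s\to KO/2,\qquad R/(\s,\la)\to KU/2 .$$
These are also called $\phi$, as are their restrictions to $A/\s$ and $A/(\s,\la)$. Let $b\in\pi_8KO$ be the Bott class. We use the following standard facts; see for instance \cite{BrG}.
\begin{enumerate}
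\item[(K1)] The groups $\pi_d(KO/2)$ for $0\le d\le4$ are $\Z/2,\Z/2,\Z/4,\Z/2,\Z/2$. They are generated by $1,\eta,\tilde\eta,\eta\tilde\eta,\eta^2\tilde\eta$, where $\tilde\eta$ has boundary $\eta$ and $2\tilde\eta=\eta^2$. The group $\pi_{2j}(KU/2)$ is $\Z/2$, and $1$ and $\tilde\eta$ are nonzero in $KU/2$.
\item[(K2)] Let $\xi$ generate $\pi_1\Sigma^\infty\RP$. Then $\xi\ne0$ in $\widetilde{KU}_1(\RP)$ and $\eta^2\xi\ne0$ in $\widetilde{KO}_3(\RP)$, while $\widetilde{KO}_0(\RP)=0$.
\item[(K3)] A class in $\pi_3\Sigma^\infty\RP$ which is nonzero in integral homology has order $4$ in $\widetilde{KU}_3(\RP)$. (The connective group $\widetilde{ku}_3(\RP)=\Z/4$ maps onto $H_3$ and injects into the periodic group.)
\end{enumerate}

\begin{lemma}\label{periodic}
For every $j\ge0$ there is a class $w_j\in\pi_{3j,2j}(A/(\s,\la))$ which is nonzero in $KU/2$. For $j\equiv0,1$ mod $4$ it lifts to a class $y_j\in\pi_{3j,2j}(A/\s)$.
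\end{lemma}

\begin{proof}
Let $w_0=1$. Since $\s\la=0$, there is $y\in\pi_{3,2}(A/\s)$ with $\delta y=\la$, and then $\phi(y)=\pm\tilde\eta$. Suppose $w_j$ has been defined. As $\s w_j$ has negative height it vanishes, so $w_j$ extends to a module map $f\colon\Sigma^{3j,2j}A/\s\to A/(\s,\la)$. Put $w_{j+1}=f(y)$. The map $\phi f$ extends to a $KU$--linear map $\Sigma^{2j}KU/2\to KU/2$. This is nonzero on the bottom class, hence an equivalence, and so $\phi(w_{j+1})\neq0$ by (K1).

The obstruction to lifting $w_j$ lies in $\pi_{3j-2,2j-2}(A/\s)$, which has height $-2$. For $j\equiv0,1$ mod $4$ its rank is $10$ or $1$ mod $12$, so it vanishes by Proposition~\ref{Acalc}(b).
\end{proof}

By (K1) we have $\phi(y_{4k})=b^k$ and $\phi(y_{4k+1})=\pm b^k\tilde\eta$. So $\la^2y_{4k}$ and $\la^2y_{4k+1}$ are nonzero in $KO/2$. Every class of negative height in $R/\s$ is a multiple of $\la$ by Proposition~\ref{Acalc}(c), and is therefore killed by $2$. With Proposition~\ref{Acalc}(b) and (c) this gives the following.

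\begin{lemma}\label{edge}
In height $-2$ the group $\pi_{n,d}(R/\s)$ is $\Z/2$ for $n=12k+4$ and $n=12k+7$, generated by $\la^2y_{4k}$ and $\la^2y_{4k+1}$, and is zero otherwise. It injects into $\pi_d(KO/2)$. \qed
\end{lemma}

\section{The first stabilization: adding a loop}\label{first}

With coefficients in $\F_2$ the range in the next theorem is due to Wang \cite{Wang}, who also found nonzero classes for $GL_n(\F_2)$ in the exceptional bidegrees.

\begin{theorem}\label{alpha}
The map $\alpha_*\colon H_i(\Aut(F_n))\to H_i(\Aut(F_{n+1}))$ is an isomorphism for $n\ge3i/2+2$. For $(n,i)=(12k+6,8k+3)$ it is surjective but not injective.
\end{theorem}

\begin{proof}
The relative groups of $\alpha$ are $H_{n+1,d}(R/\s)$, and they vanish for $3d<2n$ since $R/\s\ge-2$. This proves everything except the failure of injectivity.

Let $(n,i)=(12k+6,8k+3)$, and let $C$ be the cofiber of the map from $R(n)$ to the colimit $R(\infty)$ under $\s$. Then $C$ is $(i+1)$--connective and has finitely generated homology. The map $\phi$ induces $C\to KO/2^\infty$. The class $\la^2y_{4k+1}$ gives an element of $\pi_{i+1}C$ of order two, since $\pi_4(KO/2)$ injects into $\pi_4(KO/2^\infty)$. So $H_{i+1}(C)\otimes\F_2\ne0$.

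The target of $\alpha_*$ is already stable. If $\alpha_*$ were injective, then $H_{i+1}R(\infty)\to H_{i+1}C$ would be onto, and hence nonzero mod $2$. It therefore suffices to show that $R(n)\to R(\infty)$ is onto on $H_{i+1}(-;\F_2)$.

By \cite{Gal}, the inclusions $S_m\subset\Aut(F_m)$ induce an isomorphism on stable homology. So $H_*(R;\F_2)[\s^{-1}]$ is generated by $\s^{\pm1}$ and the iterated operations on $\s$. The latter all have positive height except for $\tau$. We can replace $\tau$ by $\ep$, since $\tau=\s\ep$ once $\s$ is inverted. A monomial of degree $i+1$ in classes of positive height has rank less than $3(i+1)/2=n$, as required.
\end{proof}

\section{The second stabilization: adding distinguished points}\label{second}

Let $d_j\colon P_q\to P_{q-1}$ forget $v_j$. For $j\ge1$ these maps are $R$--linear, and they have compatible $R$--linear sections which place $v_j$ at $v_0$. The total fiber $M_q$ of the resulting cube is thus an $R$--module summand of $P_q$, with homology $\bigcap_{j\ge1}\ker d_j$. In rank $n$ it is the spectrum of homotopy orbits of $\Aut(F_n)$ on $(BF_n)^{\wedge q}$, so
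$$H_{n,d}M_q=H_{d-q}(\Aut(F_n);(\Z^n)^{\otimes q}).$$
In particular $M_q$ is $q$--connective. By Proposition~\ref{Pcells} it has its cells in $d\ge n$.

Call a module \emph{torsion} if it becomes zero when $\s$ is inverted. By \cite{HVW}, the maps $\G_{n,s}\to\G_{n,s+1}$ for $s\ge1$ are isomorphisms on $H_i$ when $n\ge2i+2$. So $M_q$ is torsion for $q\ge1$.

\begin{lemma}\label{torsion}
Let $q\ge1$, and let $X$ be a $q$--connective torsion $R$--module with its cells in $d\ge n$. Then $X/\la\ge q$ and $X\ge q-2$.
\end{lemma}

\begin{proof}
Suppose that $Z$ is torsion and $Z/\s\ge c$. Any nonzero homotopy class of $Z$ can be multiplied by a power of $\s$ to give a nonzero class killed by $\s$, and this does not increase its height. The new class is $\delta$ of a class of height one greater. Hence $Z\ge c-1$. By Proposition~\ref{Acalc}(c), a torsion module $Z$ with its cells in heights at least $c$ therefore satisfies
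\begin{equation}\label{crude}
Z/\la\ge c-1,\qquad Z\ge c-3 .
\end{equation}

The cells of $X$ have $d\ge\max(n,q)$. They thus have height at least $q$, with equality only at $(q,q)$. The bidegree $(q+1,q)$ has height $q-2$, so by \eqref{crude} we have $\pi_{q+1,q}X=\la\cdot\pi_{q-1,q-1}X=0$. Generators of $\pi_{q,q}X$ consequently extend to a map $W\to X$, where $W$ is a wedge of copies of $\Sigma^{q,q}R/\s$.

Since $X$ is $q$--connective, $\pi_{q,q}X$ maps onto $\pi_{q,q}(\Sp\wedge_RX)$. So the cofiber of $W\to X$ is a torsion module with its cells in heights at least $q+1$. It satisfies the two desired bounds by \eqref{crude}, and $W$ satisfies them by Proposition~\ref{Acalc}(c). Hence so does $X$.
\end{proof}

In particular, for $q\ge1$,
\begin{equation}\label{Mq}
M_q/\la\ge q,\qquad M_q\ge q-2 .
\end{equation}

The group $\pi_{n,1}M_1$ consists of the coinvariants of $\Z^n$. It vanishes unless $n=1$, when it is generated by the class $x$ of a generator of $F_1\subset F_1\rtimes\Aut(F_1)$. So $\s x=0$, and $x$ extends to a module map
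$$\bar x\colon\Sigma^{1,1}R/\s\to M_1 .$$
Lemma~\ref{torsion} applies to the cofiber of $\bar x$ with $q=2$. Hence $\bar x$ is onto in height $-1$, and the induced map to $M_1/\la$ is onto in height $1$.

Let $\psi\colon M_1\to KO\wedge\RP$ be induced by $\psi_1$. The set $E_1$ of a circle has two $C_2$--orbits, and $x$ acts nontrivially on just one of them, so $\psi(x)=\xi$. The map $\psi\bar x$ induces a $KU$--linear map $\Sigma KU/2\to KU\wedge\RP$, which is injective on homotopy groups by (K2). Consequently
\begin{equation}\label{KU}
\psi\bar x(w_j)\ \text{has order two in }\widetilde{KU}_{2j+1}(\RP).
\end{equation}

\begin{lemma}\label{rankeight}
The class $\bar x(\la^2y_1)\in\pi_{8,5}M_1$ is zero.
\end{lemma}

\begin{proof}
We may localize at $2$. Let $C_4$ permute the edges of $\Theta_4$ cyclically, and take $v_0,v_1$ to be its two vertices. This gives $C_4\subset\G_{3,2}$. The set $E_1(\Theta_4)$ is the set of subsets of $\{1,2,3,4\}$, with $C_2$ acting by complementation.

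The map $H_3(C_4)\to H_3(C_2)$ induced by $\psi_1$ is a sum over the $C_4$--orbits of complementary pairs. Each term is the transfer to the stabilizer of the pair, followed by the map to $C_2$ given by its action on the pair. Only two orbits give a nontrivial action. The pair $13|24$ gives the surjection $C_4\to C_2$, which is zero on $H_3$. The pair $12|34$ gives the transfer $H_3(C_4)\to H_3(C_2)$, which is onto because $\mathbb RP^3$ doubly covers the lens space $S^3/C_4$. So $\psi_1$ is nonzero on $H_3(\G_{3,2})$.

On the summand $H_3(\G_{3,1})$, where $v_1=v_0$, the map $\psi_1$ vanishes. It is therefore nonzero on $H_{3,3}M_1$. As $M_1(3)$ is $2$--connective, its Hurewicz map is onto in degree $3$. By (K3) we obtain $u\in\pi_{3,3}M_1$ such that $\psi(\s u)=2\psi(u)$ is nonzero in $\widetilde{KU}_3(\RP)$.

The group $\pi_{4,3}(M_1/\la)$ is a quotient of $\pi_{3,2}(A/(\s,\la))$, which is generated by $w_1$ by Proposition~\ref{Acalc}(a) and Lemma~\ref{periodic}. By \eqref{KU} the image of this cyclic group in $K$--theory has order two, so $\s u$ is also a generator. Thus
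$$\bar x(y_1)=r\s u+\la m\qquad\text{with }r\in\Z_{(2)},\ m\in\pi_{2,2}M_1,$$
and $\bar x(\la^2y_1)=\la^3m$. By \eqref{cube} the mod $2$ Hurewicz image of this class is $Q_1\la\cdot\s^2m$. This vanishes because $\s^2m$ has height $-2$ and $M_1\ge-1$. Finally, $\pi_{8,5}M_1$ has order at most two by Lemma~\ref{edge}, so it injects into mod $2$ homology.
\end{proof}

\begin{theorem}\label{Medge}
We have $M_1\ge-1$. In height $-1$ the group $\pi_{n,d}M_1$ is $\Z/2$ for $n\equiv5$ mod $12$, where it is detected by $\psi$, and is zero otherwise.
\end{theorem}

\begin{proof}
The first statement is part of \eqref{Mq}. Since $\bar x$ is onto in height $-1$, Lemma~\ref{edge} leaves only the ranks $12k+5$ and $12k+8$, with groups of order at most two. In the first case $\psi\bar x(\la^2y_{4k})=b^k\eta^2\xi$, which is nonzero by (K2).

In the second case, extend $\la^2y_1$ to a module map $f\colon\Sigma^{7,4}A/\s\to A/\s$. Then $\phi f(y_{4k})=b^k\eta^2\tilde\eta\ne0$, so $f(y_{4k})$ generates $\pi_{12k+7,8k+4}(R/\s)$. We must show that $\bar x$ kills it. By Lemma~\ref{rankeight}, the map $\bar xf$ is null on the bottom cell and so factors through $\delta$. Hence
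$$\bar xf(y_{4k})=\pm\delta(y_{4k})\,m'\qquad\text{for some }m'\in\pi_{9,6}M_1 .$$
The class $\delta(y_{4k})$ is divisible by $\s$, because $\pi_{12k-1,8k-1}(A/\s)=0$ by Proposition~\ref{Acalc}(b). But $\s m'$ has height $-2$, so it is zero.
\end{proof}

\section{Conjugation by a generator}\label{conj}

The remaining forgetful map $d_0\colon\G_{n,2}\to\G_{n,1}$ sends $(w,g)\in F_n\rtimes\Aut(F_n)$ to $g$ followed by conjugation by $w$. It is not $R$--linear, so it needs a separate argument.

\begin{proposition}\label{dzero}
The map $d_0\colon H_{n,d}M_1\to H_{n,d}R$ is zero in height $-1$.
\end{proposition}

\begin{proof}
Extend $\la$ to a module map $\Sigma^{2,1}A/\s\to A$, and let $a_k\in\pi_{12k+2,8k+1}A$ be the image of $y_{4k}$. Then $a_0=\la$ and $\phi(a_k)=b^k\eta$ in $KO$. Also $\s a_k=0$, since $\s y_{4k}$ lies in $\pi_{12k+1,8k}(A/\s)=0$. By Theorem~\ref{Medge} and (K2), the classes $\la a_kx$ generate the groups in question.

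Define $\kappa\colon H_{n,d}R\to H_{n+1,d+1}R$ by $\kappa(a)=d_0(ax)$. We must show that $\kappa(\la a_k)=0$. Writing $F_{n+1}=F_n*\langle c\rangle$, the map $\kappa$ is the cross product with the generator of $H_1(\Z)$, followed by the homomorphism
$$\Aut(F_n)\times\Z\to\Aut(F_{n+1})$$
in which $\Z$ acts through conjugation by $c$. Conjugating $F_m*F_n$ by $c$ is the product of two commuting automorphisms, each conjugating one factor. Hence
$$\kappa(aa')=\pm\kappa(a)a'\pm a\kappa(a').$$
As $\s$ kills both $\la=a_0$ and $a_k$, it is enough to prove that $\kappa(a_k)$ is divisible by $\s$ for every $k\ge0$.

We first factor $\kappa$ through a module map. Free groups with a chosen primitive element $c$ form a symmetric monoidal groupoid under amalgamation along $c$. Let $R'$ be the associated graded $E_\infty$ ring, with $F_n*\langle c\rangle$ placed in rank $n$. The functor $F\mapsto F*\langle c\rangle$ is symmetric monoidal, and conjugation by $c$ is a monoidal automorphism of it. This gives a loop of $E_\infty$ maps $A\to R\to R'$. Equivalently, it gives an $A$--algebra map $T\to R'$, where $T=S^1\otimes A$ is the tensor in $E_\infty$ rings. Forgetting $c$ is $R$--linear, so we obtain an $A$--module map
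$$g\colon\Sigma^{1,0}T\to R.$$
The canonical map $S^1_+\wedge A\to T$ gives an operator $D\colon\pi_{n,d}A\to\pi_{n,d+1}T$. In homology $gD=\pm\kappa$, and the augmentation $T\to A$ kills the image of $D$.

We claim that $g(D\s)$ and $g((D\s)^2)$ vanish in integral homology. The first is $\pm d_0(\s x)=0$. The second is, up to sign, the class in $H_2(\Aut(F(u,v,c)))$ of the torus given by the commuting automorphisms $u\mapsto cuc^{-1}$ and $v\mapsto cvc^{-1}$. Now $u\mapsto cuc^{-1}$ is the product of the commuting automorphisms $l_u\colon u\mapsto cu$ and $u\mapsto uc^{-1}$, and these are conjugate under inversion of $u$. The same holds for $v$. So the class is four times that of the torus $(l_u,l_v)$. Exchanging $u$ and $v$ shows that the class of this last torus equals its own negative, which proves the claim.

The filtration of $A$ induces one on $\Sp\wedge_AT$. Since $S^1\otimes\PP(V)=\PP(V)\wedge\PP(\Sigma V)$, the associated graded ring is $\PP(S^{1,1}\vee S^{1,2}\vee S^{3,3})$, with $D\s$ as first generator. Let $X$ be the cofiber of
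$$(1,D\s,(D\s)^2)\colon A\vee\Sigma^{1,1}A\vee\Sigma^{2,2}A\to T .$$
Then $X$ has its cells in the region $d\ge n\ge1$ with $(1,1)$ and $(2,2)$ removed. The only bidegrees of height at most $4$ in this region are $(3,3)$, $(4,4)$ and $(1,2)$.

The bidegree $(12k+2,8k+2)$ of $Da_k$ has height $2$. Since $A/\s\ge-2$, only those three kinds of cells can contribute to $\pi_{12k+2,8k+2}(X/\s)$. Their contributions come from
$$\pi_{12k-1,8k-1}(A/\s),\qquad\pi_{12k-2,8k-2}(A/\s),\qquad\pi_{12k+1,8k}(A/\s),$$
all of which vanish by Proposition~\ref{Acalc}(b). So in $T/\s$ we can write
$$Da_k=t_0+t_1D\s+t_2(D\s)^2,\qquad t_j\in\pi_{*,*}(A/\s).$$
Applying the augmentation gives $t_0=0$. Applying $g$ and the claim then shows that $\kappa(a_k)$ vanishes in $H_*(R/\s)$. Thus it is divisible by $\s$.
\end{proof}

\section{The quotient map}\label{quot}

Since $\gamma$ is an isomorphism for $n\le1$, we assume $n\ge2$. Then $\G_{n,q+1}$ is the fiber product of $q+1$ copies of $\Aut(F_n)$ over $\Out(F_n)$. So the spaces $B\G_{n,q+1}$, with the face maps $d_j$, form the \v Cech nerve of $B\Aut(F_n)\to B\Out(F_n)$. Its realization is $B\Out(F_n)$.

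\begin{lemma}\label{relative}
If $(n,d)$ has height at most $1$, then
$$H_{d+1}(\Out(F_n),\Aut(F_n))\cong\operatorname{coker}\bigl(d_0\colon\pi_{n,d}M_2\to\pi_{n,d}M_1\bigr),$$
and the boundary map to $H_d(\Aut(F_n))$ is induced by $d_0$.
\end{lemma}

\begin{proof}
The filtration by skeleta, relative to the $0$--skeleton, gives a spectral sequence with normalized first page
$$E^1_{q,e}=H_{n,e}M_q\quad(q\ge1)\ \Longrightarrow\ H_{q+e}(\Out(F_n),\Aut(F_n)).$$
The first differential and the boundary map from the column $q=1$ are given by $d_0$. In total degree $d+1$ the $q$th term has height at most $4-3q$, so by \eqref{Mq} it vanishes for $q\ge2$. In total degree $d+2$ it has height at most $7-3q$, so it vanishes for $q\ge3$. This leaves the stated cokernel in homology. By \eqref{Mq}, homology and homotopy agree for $M_1$ and $M_2$ in heights at most $1$.
\end{proof}

\begin{theorem}\label{main}
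For $3i\le2n+2$ the group $H_i(\Out(F_n),\Aut(F_n))$ is zero, except when $(n,i)=(12k+5,8k+4)$. In that case it is $\Z/2$, and its boundary map to $H_{i-1}(\Aut(F_n))$ is zero.
\end{theorem}

\begin{proof}
The inequality says that $(n,i-1)$ has height at most $-1$. There $M_2$ has no homotopy, by \eqref{Mq}. So Lemma~\ref{relative} identifies the relative group with $\pi_{n,i-1}M_1$, and we apply Theorem~\ref{Medge} and Proposition~\ref{dzero}.
\end{proof}

\begin{theorem}\label{sharp}
The group $H_i(\Out(F_n),\Aut(F_n))$ is nonzero after localization at $2$ in the following cases:
\begin{enumerate}
\item[(a)] $(n,i)=(3j+1,2j+2)$, where $j\ge1$ and $j\not\equiv2$ mod $4$;
\item[(b)] $(n,i)=(12k+3,8k+3)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Forgetting the chosen point over $v_0$ identifies $E_1(d_0G)$ with the quotient of $E_2(G)$ by the diagonal subgroup of $C_2^2$. Hence $\psi_1d_0=s\psi_2$, where $s$ is induced by the sum map $C_2^2\to C_2$. As $\psi_2$ is $R$--linear, it follows that $\psi d_0$ takes multiples of $\la^r$ in $M_2$ to multiples of $\eta^r$.

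In case (a) the bidegree $(n,i-1)$ has height $1$. By \eqref{Mq}, every class of $M_2$ in this height is a multiple of $\la$. So the homomorphism $\pi_{n,i-1}M_1\to\widetilde{KU}_{2j+1}(\RP)$ given by $\psi$ kills the image of $d_0$. By Lemma~\ref{relative} it factors through the relative group, and its target is $2$--primary. It remains to see that it is nonzero. The obstruction to lifting $\bar x(w_j)$ from $M_1/\la$ to $M_1$ lies in $\pi_{3j-1,2j-1}M_1$, which vanishes for $j\not\equiv2$ mod $4$ by Theorem~\ref{Medge}. Any lift has nonzero image by \eqref{KU}.

In case (b) the height is $0$, and every class of $M_2$ in this height is a multiple of $\la^2$ by \eqref{Mq}. So $\psi d_0$ takes values in $\eta^2\widetilde{KO}_{8k}(\RP)=0$. On the other hand $\psi\bar x(\la y_{4k})=b^k\eta\xi$ has order two by (K2).
\end{proof}

By Theorems~\ref{main} and~\ref{sharp}, the relative homology of $\gamma$ vanishes through degree $\lfloor(2n+1)/3\rfloor$ for all $n\ge 2$, and is nonzero in the next degree whenever $n\equiv1,3,4,5,10$ mod $12$.

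\begin{corollary}\label{cor}
The map $\gamma_*\colon H_i(\Aut(F_n))\to H_i(\Out(F_n))$ has the following properties.
\begin{enumerate}
\item[(a)] It is an isomorphism for $n>3i/2$.
\item[(b)] It is not injective when $i\equiv3$ mod $4$ and $n=(3i-1)/2$.
\item[(c)] It is surjective for $n\ge3i/2-1$, except when $(n,i)=(12k+5,8k+4)$. In that case its cokernel is $\Z/2$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (c) is Theorem~\ref{main} in degree $i$. If $n>3i/2$ then $3(i+1)\le2n+2$, so the same theorem in degree $i+1$ gives injectivity. With (c) this proves (a).

In (b) we have $(n,i)=(3j+1,2j+1)$ with $j$ odd, so $n$ is even. The fiber of $B\Aut(F_n)\to B\Out(F_n)$ is a graph of odd Euler characteristic $1-n$. The Becker--Gottlieb transfer \cite{BG} followed by $\gamma_*$ is multiplication by this number, so after localization at $2$ the map $\gamma_*$ is onto in all degrees. Its localized kernel in degree $i$ is then the localized relative group in degree $i+1$, which is nonzero by Theorem~\ref{sharp}(a).
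\end{proof}

\begin{corollary}
The group $H_i(\Out(F_n))$ is isomorphic to the stable homology group $H_i(S_\infty)$ for all $n\ge3i/2+2$. It is not isomorphic to this group when $(n,i)=(12k+6,8k+3)$.
\end{corollary}

\begin{proof}
In both cases $n>3i/2$, so by Corollary~\ref{cor} we may replace $\Out(F_n)$ by $\Aut(F_n)$. Now apply Theorem~\ref{alpha} and \cite{Gal}. For the second statement, note that a finitely generated abelian group is not isomorphic to a proper quotient of itself.
\end{proof}

\end{document}
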